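\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}

\title{On nonlinear stabilization of peakons in the $b$-family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Numerical experiments of Holm and Staley indicate that the peakons of
the $b$-family of Camassa-Holm equations are stable precisely when
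$b>1$. Proofs are known in the two integrable cases $b=2$ and $b=3$. We
settle the question for all $b$, in the class of solutions with
nonnegative momentum. If $b>1$, the peakon is orbitally and
asymptotically stable under perturbations that are small in $L^1$, and
if $b\le1$ it is unstable. The norm matters: for every $b>1$ other than
$2$ and $3$, the peakon is unstable in $H^1$. The stability proof uses
no conserved energy. It relies on a mechanism of nonlinear
stabilization described by Gallay, Texier and Zumbrun, in which an
amplitude-dependent shift removes a perturbation from the region where
it is amplified.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The usual way to prove that a solitary wave is stable, going back to
Benjamin \cite{Be}, is to show that it is an extremum of one conserved
quantity when the others are fixed. The peaked solitary waves, or
peakons, of the Camassa-Holm and Degasperis-Procesi equations were
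treated in this way. These two equations belong to a one-parameter
family, all members of which have the same peakons \cite{DHH}. On the
basis of numerical experiments, Holm and Staley \cite{HS} proposed in
2003 that the peakons are stable when the parameter $b$ is larger than
one, and lose their stability at $b=1$.

For general $b$, neither of the standard tools applies. No conserved
energy is known that singles out the peakon, and the linearized equation
is exponentially unstable, even in the two cases where nonlinear
stability is a theorem. To our knowledge, stability has not been proved
for any $b\neq2,3$. In this paper we decide the question for all $b$,
for solutions with nonnegative momentum. Our starting point is the
observation of Gallay, Texier and Zumbrun \cite{GTZ} that, in hyperbolic
equations, the nonlinearity can defeat an exponential linear instability.

\subsection{Formulation of the problem}

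The $b$-family is
\begin{equation}\label{beq}
  m_t+um_x+bu_xm\,=\,0\,,\qquad m=u-u_{xx}\,,\qquad x\in\R\,.
\end{equation}
We write $k=b-1$, $\varphi(x)=e^{-|x|}$ and $\mu=m/2$, so that
$u=\varphi*\mu$. The peakon of speed $c>0$ is the weak solution
$c\varphi(x-ct)$, for which $\mu$ is a Dirac mass. We work in the cone
\[
  Y_+\,=\,\{\varphi*\mu\ |\ \mu\hbox{ is a finite nonnegative measure on }\R\}\,,
\]
which is the standard setting for the global Cauchy problem. The
\emph{mass} $M=\mu(\R)=\frac12\|u\|_{L^1}$ is conserved.

\begin{definition}\label{def:stab}
The peakon $c\varphi$ is \emph{stable in a normed space $Z$} if, for any
$\e>0$, there is $\delta>0$ such that every solution with $u_0\in Y_+$
and $\|u_0-c\varphi\|_Z\le\delta$ satisfies
$\inf_y\|u(t)-c\varphi(\cdot-y)\|_Z\le\e$ for all $t\ge0$.
\end{definition}

\begin{problem}\label{prob}
{\em For which values of $b$, and in which spaces, is the peakon stable?}
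\end{problem}

\subsection{Classical results}

The following facts are known.

\smallskip
(1) \emph{The integrable cases.} For $b=2$, Constantin and Strauss
\cite{CS} proved stability in $H^1$, with no sign condition on the
momentum. For $b=3$, Lin and Liu \cite{LL} proved stability in an
$L^2$-type norm for nonnegative momentum, and this sign condition was
partly relaxed in \cite{KM}. Both proofs use a quadratic and a cubic
conservation law. Molinet obtained asymptotic stability in $Y_+$ for
$b=2$ \cite{Mo1} and $b=3$ \cite{Mo2}. The second of these papers is the
closest to ours. It proves a rigidity theorem for localized solutions
that is valid for all $b\ge1$, but the application to stability is
limited to the case where orbital stability was available.

\smallskip
(2) \emph{Linear instability.} Natali and Pelinovsky \cite{NP} showed
that the linearization at the Camassa-Holm peakon has exponentially
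growing solutions in $H^1$. Lafortune and Pelinovsky \cite{LP1} proved
spectral instability in $L^2$ for the whole family. Spectral results and
numerical evidence for the transition at $b=1$ are given in \cite{CPKL}.

\smallskip
(3) \emph{Smooth waves.} On a nonzero constant background, \eqref{beq}
has smooth solitary waves, which are stable for all $b>1$
\cite{LP2,LoL}. The proof uses conserved functionals that require $m$ to
be a positive function, and it does not cover peakons.

\subsection{Results and examples}

Our answer to Problem~\ref{prob} has three parts.

\smallskip
(4) We begin with the mechanism. In \cite[Section 3.2]{GTZ} the map
$u\mapsto2u(2x-|u|_\infty^2)$ is considered on the interval $[-1,0]$.
Its linear part doubles the amplitude of a perturbation and halves its
support. The nonlinear shift is very small, but it eventually exceeds
the width of the support, and the perturbation then leaves the region
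where it grows. The same thing happens near a peakon.

\begin{example}\label{ex:two}
Consider two peakons with masses $p_1+p_2=1$, the second one at distance
$r>0$ in front of the first. Then \cite{DHH}
\begin{equation}\label{two}
  \dot p_2=kp_1p_2e^{-r}\,,\qquad \dot r=(1-e^{-r})(p_2-p_1)\,,\qquad
  D:=p_1p_2(1-e^{-r})^k=\mathrm{const}\,.
\end{equation}
Let $k>0$. As long as $p_2$ and $r$ are small, $p_2$ grows like $e^{kt}$
and $r$ shrinks like $e^{-t}$. When $p_2$ reaches $1/2$, the crest moves
from the first peakon to the second, which is a shift of order
$D^{1/k}$. From then on the perturbation is $p_1$. It lies behind the
crest, where it is damped and carried away.
\end{example}

(5) A general perturbation undergoes infinitely many such exchanges,
which overlap in time. We show that their total effect is controlled by
\begin{equation}\label{Ddef}
  D(u)\,=\,\frac12\iint\psi(x-y)\,\mu(\mathrm{d}x)\mu(\mathrm{d}y)\,,
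  \qquad \psi(r)=(1-e^{-|r|})^k\,.
\end{equation}
This functional vanishes only on peakons and at $u=0$. For $b=2,3$ it is
a combination of $M^2$ and the quadratic conservation law. For the other
values of $b>1$ it is not conserved. Our main result is:

\begin{theorem}\label{main}
Let $b>1$. There are constants $\e_0,C>0$, depending only on $b$, such
that any solution with $u_0\in Y_+$ and $D(u_0)\le\e_0M^2$ satisfies
\begin{equation}\label{Dbound}
  D(u(t))\,\le\,C\,D(u_0)\,,\qquad\hbox{for all }t\in\R\,.
\end{equation}
Moreover, if $u_0\in Y_+$ and $\|u_0-c\varphi\|_{L^1}\le\e c$ with
$\e>0$ small enough, then
\begin{equation}\label{orb}
  \sup_{t\in\R}\,\inf_{y\in\R}\|u(t)-c\varphi(\cdot-y)\|_{W^{1,1}}
  \,\le\,Cc\,\e^\alpha\,,\qquad
  \alpha=\min\Bigl(\frac k2\,,\,\frac12\,,\,\frac1k\Bigr)\,.
\end{equation}
\end{theorem}

Since $|u_x|\le u\le M$ in $Y_+$, the solution in \eqref{orb} also stays
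close to the peakon in $H^1$ and in $L^\infty$. In
Section~\ref{sec:asym} we show that it converges, in the moving frame,
to a peakon with a nearby speed.

\smallskip
(6) The hypotheses are sharp in two respects. For $b\le1$ the peakon is
unstable (Proposition~\ref{prop:low}). For $b>1$ with $b\neq2,3$, the
peakon is unstable in $H^1$ (Proposition~\ref{prop:H1}), so that the
results in (1) do not extend to the rest of the family in their original
form. The reason is that a large peakon which meets two small ones can
lose an amount of mass proportional to their size. A long train of such
pairs is small in $H^1$, but not in $L^1$.

\subsection{Conclusion}

In the sense of Definition~\ref{def:stab}, the peakon is stable in $L^1$
if and only if $b>1$, and stability in $H^1$ is confined to the two
integrable equations.

We prove nothing about momenta that change sign. Some restriction of
this kind is needed for solutions to remain Lipschitz. Indeed, if $k>0$
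and $p_2<0$ in \eqref{two}, however small $|p_2|$ is, then $r$ reaches
zero in finite time and the masses diverge. We also leave open the
behavior of large solutions, which according to \cite{HS} should split
into trains of peakons.

\subsection{Further comments}

From \cite{GTZ} we take the idea of playing the growth of the amplitude
against the contraction of the support, until a shift ends the growth.
Here the shift is the motion of the median of $\mu$ relative to the
characteristics. The linear rates are perturbed over arbitrarily long
times, so we never estimate amplitudes and lengths separately. We
compare them by a bounded distortion argument, of the kind familiar in
one-dimensional dynamics. The weighted estimate of
Section~\ref{sec:flux} is a variant of the monotonicity formulas of
Martel and Merle \cite{MM}, which were adapted to peakons in
\cite{EM,Mo1,Mo2}.


\section{Transport of the momentum}\label{sec:transport}

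In Sections \ref{sec:transport}--\ref{sec:asym} we assume $b>1$, and $C$
denotes constants that depend only on $b$. The measure $\mu$ at time $t$
is written $\mu^t$. Weak solutions are defined by the equation
\[
  u_t+uu_x+\frac14\,\varphi'*\bigl(bu^2+(3-b)u_x^2\bigr)\,=\,0\,.
\]
We use the following result; see \cite{EY} and \cite{Mo2}, and
\cite{CM} for the original case $b=2$.

\begin{proposition}\label{cauchy}
For any $u_0\in Y_+$ there is a unique global weak solution which is
Lipschitz in $(x,t)$ and takes its values in $Y_+$, with bounded mass.
The mass is constant. If $u_0\in H^\infty(\R)$, the solution is smooth.
\end{proposition}

Solutions with bounded masses are uniformly Lipschitz, with $u_x$
bounded in $BV$. By compactness and uniqueness, vague convergence of
initial measures with bounded masses therefore implies locally uniform
convergence of the solutions. If the masses converge to the mass of the
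limit, the measures $\mu^t$ converge narrowly for each $t$.

Equation \eqref{beq} is invariant under $u\mapsto\lambda u(x,\lambda t)$
and $u\mapsto u(-x,-t)$, so we may assume $M=1$ and $t\ge0$. We call a
solution \emph{regular} if $\mu^0$ is the convolution of a probability
measure with a Gaussian. Every solution of mass one is a limit of
regular solutions. For a regular solution we set
\[
  A(x)=\int_x^\infty e^{x-y}\mu(\mathrm{d}y)\,,\qquad
  B(x)=\int_{-\infty}^xe^{y-x}\mu(\mathrm{d}y)\,,\qquad
  F(x)=\mu\bigl((x,\infty)\bigr)\,.
\]
Then $u=A+B\le1$, $u_x=A-B$, $u_{xx}=u-2\mu$ and $(AB)_x=u_x\mu$. Thus
\eqref{beq} takes the form
\begin{equation}\label{cons}
  \partial_t\mu+\partial_x(u\mu+kAB)\,=\,0\,.
\end{equation}
Let $q(\xi,t)$ be the characteristic defined by $\partial_tq=u(q,t)$ and
$q(\xi,0)=\xi$. We call $\xi$ its \emph{label}. With $J=\partial_\xi q$
and $w=\mu(q,t)J$, we have
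\begin{equation}\label{Jw}
  \partial_tJ=u_x(q,t)\,J\,,\qquad w(\xi,t)=w(\xi,0)\,J(\xi,t)^{-k}\,.
\end{equation}
The \emph{length} and the \emph{mass} of an interval of labels at time
$t$ are the integrals of $J$ and $w$ over that interval. In a unit of
time they change by factors of at most $e$ and $e^k$. From \eqref{cons}
we obtain
\begin{equation}\label{mono}
  \ddt F(q(\xi,t),t)\,=\,kAB\,\ge\,0\,,
\end{equation}
so the mass behind a characteristic never increases. Integrating
$u_{xx}=u-2\mu$ between two characteristics gives, for $\xi'<\xi$,
\begin{equation}\label{dist}
  -2\,\mathrm{mass}\,[\xi',\xi]\,\le\,
  \ddt\ln\frac{J(\xi,t)}{J(\xi',t)}\,\le\,\mathrm{length}\,[\xi',\xi]\,.
\end{equation}

Let $X(t)$ be the median of $\mu^t$, and let
$\Delta(t)=\int\psi(x-X(t))\,\mu^t(\mathrm{d}x)$. Writing
$D(t)=D(u(t))$, we have
\begin{equation}\label{DDelta}
  \frac14\,\Delta(t)\,\le\,D(t)\,\le\,2^k\Delta(t)\,,\qquad
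  |\dot D(t)|\,\le\,3kD(t)\,.
\end{equation}
The first inequality holds because, for each $x$, half of the mass lies
on the other side of $X$. The second follows from
$\psi(x-y)\le2^k(\psi(x-X)+\psi(y-X))$, and remains true if $X$ is
replaced by any other point. For the third, we write \eqref{Ddef} in
terms of labels. Since $|u_x|\le1$, each of the three factors then has a
logarithmic derivative of modulus at most $k$.


\section{Stabilization of the peakon}\label{sec:stab}

Theorem~\ref{main} is a consequence of the following estimate, whose
constant does not depend on the length of the time interval.

\begin{proposition}\label{key}
There are $\delta>0$ and $C_1>0$, depending only on $b$, with the
following property. If $N\ge1$ is an integer and a regular solution
satisfies
\begin{equation}\label{H}
  \mu^t\bigl(\{|x-X(t)|>\delta\}\bigr)\,\le\,\delta\,,\qquad 0\le t\le N+1\,,
\end{equation}
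then $\Delta(N)\le C_1\Delta(0)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider a regular solution, and set $C_0=\max(1,2^{k+2}C_1)$. Suppose
that $D(n)\le C_0D(0)$ for $0\le n\le N-1$. By \eqref{DDelta}, we have
$\Delta\le4e^{6k}C_0D(0)$ on $[0,N+1]$. This implies \eqref{H} if
$D(0)\le2\e_0$ and $\e_0$ is small enough. Proposition~\ref{key} then
gives $D(N)\le C_0D(0)$. By induction and \eqref{DDelta}, we obtain
\eqref{Dbound} for regular solutions, and also \eqref{H} for all
$t\ge0$. The general case follows because $D$ is continuous under narrow
convergence.

To prove \eqref{orb} we rescale so that $c=1$. Then $|M-1|\le\e/2$. With
$g(x)=1-e^{-x^2}$, we have
\[
  \int g\dd\mu^0\,=\,\frac12\int(g-g'')(u_0-\varphi)\dd x\,\le\,C\e\,.
\]
By Jensen's inequality, $D(u_0)\le C\int\psi\dd\mu^0\le
C\e^{\min(1,k/2)}$. On the other hand, if $X$ is a median of $\mu^t$,
\[
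  \|u(t)-M\varphi(\cdot-X)\|_{W^{1,1}}\,\le\,
  C\int(1-e^{-|x-X|})\,\mu^t(\mathrm{d}x)\,\le\,C\,D(t)^{\min(1,1/k)}\,.
\]
Together with \eqref{Dbound}, these bounds give \eqref{orb}.
\end{proof}

The rest of this section is the proof of Proposition~\ref{key}. All
times belong to $[0,N+1]$, and $\delta$ is as small as needed in terms
of $b$. We fix
\[
  R_0=\ln(8+16k)\,,\qquad R=R_0+3\,,\qquad
  \gamma=\tfrac12\,e^{-R-2}\tanh(k/2)\,.
\]

\subsection{The flow near the crest}

Let $\xi(t)$ be the label of the median, which is increasing by
\eqref{mono}. We write $\xi_n=\xi(n)$, $X_n=X(n)$, and
$r(\xi,t)=q(\xi,t)-X(t)$.

Let $r=x-X(t)$. If $|y-X(t)|\le\delta$, then
$|\varphi(x-y)-\varphi(r)|\le\delta$. The other points $y$ carry a mass
of at most $\delta$. Hence
\begin{equation}\label{approx}
  A=\varphi(r)F+O(\delta)\,,\qquad B=\varphi(r)(1-F)+O(\delta)\,,\qquad
  u=\varphi(r)+O(\delta)\,.
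\end{equation}
Since either $|r|\le\delta$ or $F(1-F)\le\delta$, equation \eqref{mono}
becomes $\dot F=kF(1-F)+O(\delta)$ along every characteristic. This has
three consequences.

\smallskip
(a) If $|t-s|\le2$, Gronwall's lemma gives
$F(q(\xi(s),t),t)=(1+e^{-k(t-s)})^{-1}+O(\delta)$. In particular this
value lies in $(\delta,1-\delta)$, so that $|r(\xi(s),t)|\le\delta$.

\smallskip
(b) By \eqref{approx}, the characteristic in (a) has speed
$1+O(\delta)$. Thus, for $|t-s|\le1$, we have
$X(t)-X(s)=t-s+O(\delta)$, and $|r(\xi,t)-r(\xi,s)|\le2$ for every label
$\xi$.

\smallskip
(c) Assume $|r(\xi,t)|\le R+2$. Then
\begin{equation}\label{hyp}
\begin{aligned}
  u_x(q(\xi,t),t)&\,\le\,-\gamma&&\quad\hbox{if }\ \xi\ge\xi_j\ \hbox{ and }\ t\le j-1\,,\\
  u_x(q(\xi,t),t)&\,\ge\,\gamma&&\quad\hbox{if }\ \xi\le\xi_j\ \hbox{ and }\ t\ge j+1\,.
\end{aligned}
\end{equation}
Indeed $u_x=\varphi(r)(2F-1)+O(\delta)$. By (a) and \eqref{mono}, we
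have $2F-1\le-\tanh(k/2)+O(\delta)$ in the first case, and
$2F-1\ge\tanh(k/2)-O(\delta)$ in the second.

\smallskip
Thus lengths contract and masses grow in front of the crest, and the
opposite happens behind it.

\subsection{The incoming flux}\label{sec:flux}

Let $\bar X$ be the piecewise affine function with $\bar X(n)=X_n$. By
(b), it differs from $X$ by $O(\delta)$, and its slope is at least
$3/4$. Let $\chi(r)=0$ for $r\le R_0$, and
$\chi(r)=1-e^{-(r-R_0)/2}$ for $r\ge R_0$. Given $y\ge0$, we evaluate
$\chi$ and $\chi'$ at $x-\bar X(t)-y$. On the support of $\chi'$ we have
$B\le u\le2e^{-R_0}$. Since $\chi'(r)\le e^{(r'-r)/2}\chi'(r')$ for
$r\le r'$, Fubini's theorem gives $\int\chi'A\dd x\le2\int\chi'\dd\mu$.
It follows from \eqref{cons} that
\begin{equation}\label{virial}
  \ddt\int\chi\dd\mu\,=\,\int\chi'\,(u-\dot{\bar X})\dd\mu+k\int\chi'AB\dd x
  \,\le\,-\frac12\int\chi'\dd\mu\,,
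\end{equation}
because $(2+4k)e^{-R_0}=1/4$.

Take $y=0$, so that $\int\chi\dd\mu^0\le C\Delta(0)$. Let $L>R$. The
labels located in $X_n+[R,L]$ at time $n$ remain in
$\bar X(t)+[R_0+1,L+1]$ for $t\in[n,n+1]$, and their mass changes by a
factor of at most $e^k$. Integrating \eqref{virial}, we find
\begin{equation}\label{flux}
  \mu^N\bigl([X_N+R,\infty)\bigr)\,\le\,C\Delta(0)\,,\qquad
  \sum_{n=0}^N\mu^n\bigl(X_n+[R,L]\bigr)\,\le\,C_L\,\Delta(0)\,.
\end{equation}

\subsection{Amplification in front of the crest}\label{sec:in}

Let $0\le j\le N$, and let $\xi$ be a label with $0\le r(\xi,j)<R$. Its
\emph{entry time} $\tau$ is the largest integer $n\in[0,j]$ such that
$r(\xi,n)\ge R$, and we set $\tau=0$ if there is no such integer. By
(b), we have $r(\xi,t)\le R+2$ on $[\tau,j]$. Moreover, either $\tau=0$
or $r(\xi,\tau)\in[R,R+2]$. We claim that
\begin{equation}\label{in}
  r(\xi,j)^k\,w(\xi,j)\,\le\,C\,r(\xi,\tau)^k\,w(\xi,\tau)\,.
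\end{equation}

For $t\in[\tau,j]$, all labels in $[\xi_j,\xi]$ satisfy $0\le r\le R+2$.
By \eqref{Jw} and \eqref{hyp}, the mass $P(t)\le1$ of this interval
satisfies $\dot P\ge k\gamma P$ on $[\tau,j-1]$. Hence
$\int_\tau^jP\dd t\le1+(k\gamma)^{-1}$. The first inequality in
\eqref{dist} now gives
\[
  J(\xi',j)\,\le\,C\,\frac{J(\xi,j)}{J(\xi,\tau)}\,J(\xi',\tau)\,,
  \qquad \xi'\in[\xi_j,\xi]\,.
\]
We integrate in $\xi'$. The length of $[\xi_j,\xi]$ is equal to
$r(\xi,j)$ at time $j$, and is at most $r(\xi,\tau)$ at time $\tau$.
Raising the result to the power $k$ and using \eqref{Jw}, we obtain
\eqref{in}.

Suppose now that each label in some set is assigned one such index $j$,
and hence one entry time. Sorting the labels according to $\tau$, we see
from \eqref{flux} that the integral of the right-hand side of \eqref{in}
over this set is at most
\[
  C\int_{0\le x-X_0\le R+2}(x-X_0)^k\,\mu^0(\mathrm{d}x)
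  +C\sum_{n=1}^N\mu^n\bigl(X_n+[R,R+2]\bigr)\,\le\,C\Delta(0)\,.
\]
We use this twice. First, we take $j=N$ for all labels with
$0\le r(\xi,N)<R$. Together with \eqref{flux}, this yields
\begin{equation}\label{front}
  \int_{x>X_N}\psi(x-X_N)\,\mu^N(\mathrm{d}x)\,\le\,C\Delta(0)\,.
\end{equation}
Next, let $\ell_j$ be the length of $[\xi_j,\xi_{j+1}]$ at time $j$. It
measures the shift of the crest, relative to the characteristics,
between times $j$ and $j+1$. For $0\le j\le N-1$, we assign the index
$j$ to the labels in $[\xi_{j+1},\xi_{j+2})$. By (a), these labels
satisfy $\ell_j\le r(\xi,j)\le\delta$, and their mass at time $j$ is at
least $C^{-1}$. Therefore
\begin{equation}\label{shifts}
  \sum_{j=0}^{N-1}\ell_j^k\,\le\,C\Delta(0)\,.
\end{equation}

\subsection{Expulsion behind the crest}\label{sec:out}

Let $\xi<\xi_N$. We set $\xi_{-1}=-\infty$, and we define $j\ge-1$ by
$\xi\in[\xi_j,\xi_{j+1})$. The \emph{exit time} $\sigma$ of $\xi$ is the
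smallest integer $n\in[0,N]$ such that $r(\xi,n)\le-R$, and we set
$\sigma=N$ if there is no such integer. Assume for the moment that
$\sigma\ge1$. By (a) and (b), we have $\sigma\ge j+1$ and
$-R-2\le r(\xi,t)\le0$ on $[j+1,\sigma]$.

The interval $[\xi,\xi_\sigma]$ is the union of the intervals
$I_i=[\xi_i,\xi_{i+1}]\cap[\xi,\infty)$ with $j\le i\le\sigma-1$. At
time $i+1$, the length of $I_i$ is at most $e\ell_i$, where we agree
that $\ell_{-1}=|r(\xi,0)|$. For $t\in[i+1,\sigma]$, the length
$\Lambda(t)$ of $[\xi,\xi_{i+1}]$ is at most $R+2$. By \eqref{hyp}, it
satisfies $\dot\Lambda\ge\gamma\Lambda$ for $t\ge i+2$. Hence
$\int_{i+1}^\sigma\Lambda\dd t\le C$. The second inequality in
\eqref{dist} then shows that the length of $I_i$ at time $\sigma$ is at
most
\[
  C\ell_i\,\frac{J(\xi,\sigma)}{J(\xi,i+1)}\,\le\,
  Ce^{-\gamma(i-j)}\ell_i\,\frac{J(\xi,\sigma)}{J(\xi,j+1)}\,,
\]
where \eqref{hyp} was used again, for the label $\xi$ on $[j+2,i+1]$. We
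sum over $i$, observing that
$\sum_ie^{-\gamma(i-j)}\ell_i\le C\max_ie^{-\gamma(i-j)/2}\ell_i$. In
view of \eqref{Jw}, this gives
\[
  |r(\xi,\sigma)|^k\,w(\xi,\sigma)\,\le\,
  C\,w(\xi,j+1)\sum_{i=j}^{N-1}e^{-k\gamma(i-j)/2}\,\ell_i^k\,.
\]

We now integrate in $\xi$. For each $j$, the integral of $w(\cdot,j+1)$
is at most one, so the terms with $i\ge0$ are controlled by
\eqref{shifts}. The term $i=-1$ occurs only for labels with
$-R<r(\xi,0)<0$, and contributes at most $C\Delta(0)$. The labels with
$\sigma=0$, which were set aside, contribute at most $\Delta(0)$ to the
integral below. Thus
\begin{equation}\label{out}
  \int_{\xi<\xi_N}\psi\bigl(r(\xi,\sigma)\bigr)\,w(\xi,\sigma)\dd\xi
  \,\le\,C\Delta(0)\,.
\end{equation}

It remains to account for the labels that have already left. Let $\cE_n$
be the set of labels such that $r(\xi,n')\le-R$ for some integer
$n'\in[0,n]$, and let $\cE_{-1}=\emptyset$. Let $e_n$ be the mass of
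$\cE_n\setminus\cE_{n-1}$ at time $n$. By \eqref{out},
\begin{equation}\label{exit}
  \sum_{n=0}^Ne_n\,\le\,C\Delta(0)\,.
\end{equation}
Each $\cE_n$ is a left half-line, so its mass is nonincreasing in time
by \eqref{mono}. By induction on $n$, the mass of $\cE_N$ at time $N$ is
at most $e_0+\dots+e_N$. The labels $\xi<\xi_N$ outside $\cE_N$ have
$\sigma=N$, and are covered directly by \eqref{out}. We conclude that
\[
  \int_{x<X_N}\psi(x-X_N)\,\mu^N(\mathrm{d}x)\,\le\,C\Delta(0)\,.
\]
Together with \eqref{front}, this proves Proposition~\ref{key}.\qed


\section{Convergence to a peakon}\label{sec:asym}

The summability of the incoming and outgoing fluxes also determines the
behavior at infinity.

\begin{proposition}\label{prop:asym}
Let $b>1$ and $u_0\in Y_+\setminus\{0\}$, with $D(u_0)\le\e_0M^2$ and
$\e_0$ small enough. There exists $c_\infty$, with
$0\le M-c_\infty\le CD(u_0)/M$, such that the following holds. If $X(t)$
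is any median of $\mu^t$, then $X(t)/t\to c_\infty$ as $t\to+\infty$, and
\[
  u\bigl(X(t)+\cdot\,,t\bigr)\,\longrightarrow\,c_\infty\varphi
  \quad\hbox{in }H^1(-L,\infty)\,,\qquad\hbox{for every }L>0\,.
\]
\end{proposition}

\begin{proof}
We take $M=1$ and first consider a regular solution, for which \eqref{H}
holds for all $t\ge0$. We claim that, for $0<\e\le1$ and $L>R$,
\begin{equation}\label{annulus}
  \sum_{n\ge0}\mu^n\bigl(\{\e<|x-X_n|<L\}\bigr)\,\le\,C_{\e,L}\,.
\end{equation}
The labels with $R\le r(\xi,n)<L$ are covered by \eqref{flux}. For the
others, there is an integer $K=K(\e,L)$ with the following properties.

If $\e<r(\xi,n)<R$, the interval $[\xi_n,\xi]$ contracts at rate
$\gamma$ between the entry time $\tau$ and time $n-1$. Hence
$n-\tau\le K$. For $n>K$ the label thus lies in $X_\tau+[R,R+2]$ at time
$\tau$.

If $r(\xi,n)<-\e$ and $\xi\notin\cE_n$, the interval $[\xi,\xi_n]$
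expands at rate $\gamma$ from time $n+1$ until $\xi$ exits. This must
happen by time $n+K$.

If $r(\xi,n)>-L$ and $\xi\in\cE_n$, the exit took place no earlier than
time $n-K$. Indeed, after its exit a characteristic has speed at most
$1/4$, so that $r$ decreases by at least $1/2$ in each unit of time.

Since $w$ changes by a factor of at most $e^{kK}$ in $K$ units of time,
\eqref{annulus} follows from \eqref{flux} and \eqref{exit}. In addition,
\eqref{mono} and (b) imply
\begin{equation}\label{rear}
  \mu^{n+1}\bigl(\{x<X_{n+1}-R\}\bigr)\,\le\,\mu^n\bigl(\{x\le X_n-R+2\}\bigr)\,,
\end{equation}
and \eqref{virial} implies, for $y\ge0$ and $t\ge0$,
\begin{equation}\label{tight}
  \int\chi(x-\bar X(t)-y)\,\mu^t(\mathrm{d}x)\,\le\,
  \int\chi(x-X_0-y)\,\mu^0(\mathrm{d}x)\,.
\end{equation}

We now approximate a general solution by regular ones. Along a
subsequence, the medians at each time $n$ converge to a median $X_n$ of
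the limit. Inequalities \eqref{annulus}--\eqref{tight} are preserved
under narrow convergence. By \eqref{annulus} and \eqref{tight}, the mass
to the right of $X_n+\e$ tends to zero for every $\e>0$. By
\eqref{annulus} and \eqref{rear}, the numbers
$h_n=\mu^n(\{x<X_n-R\})$ are nonincreasing up to summable errors, so
they converge. Let $c_\infty=1-\lim h_n$. Then
$1-c_\infty\le CD(u_0)$ by \eqref{Dbound}, and $\mu^n(X_n+\cdot)$
converges vaguely to $c_\infty\delta_0$.

By the continuity property stated after Proposition~\ref{cauchy},
$u(X_n+x,n+s)$ converges to $c_\infty\varphi(x-c_\infty s)$, locally
uniformly in $(x,s)$. As $c_\infty>1/2$, all medians satisfy
$X(n+s)-X_n\to c_\infty s$, uniformly for $s\in[0,1]$. This gives
$X(t)/t\to c_\infty$ and locally uniform convergence of
$u(X(t)+\cdot,t)$. The convergence holds in $H^1_{\rm loc}$ because
$u_x$ is bounded in $BV$. Finally, \eqref{tight} shows that the $H^1$
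norm of $u(t)$ on $(X(t)+L,\infty)$ is small for large $L$, uniformly in
$t$.
\end{proof}


\section{Examples of instability}\label{sec:inst}

All examples in this section are multipeakons
$u=\sum_{i=1}^np_i\varphi(\cdot-q_i)$, with $p_i>0$ and
$q_1<\dots<q_n$. Such a function is a weak solution provided \cite{DHH}
\begin{equation}\label{ode}
  \dot q_i=\sum_jp_j\,e^{-|q_i-q_j|}\,,\qquad
  \dot p_i=kp_i\sum_j\mathrm{sgn}(i-j)\,p_j\,e^{-|q_i-q_j|}\,.
\end{equation}
The total mass, the signs of the masses and the order of the positions
are preserved, so these solutions are global. By scaling, it is enough
to treat the peakon of speed one.

\subsection{The case $b\le1$}

Here two peakons suffice.

\begin{proposition}\label{prop:low}
If $b\le1$, the peakon is unstable in $L^1$ and in $H^1$.
\end{proposition}

\begin{proof}
Take the solution of \eqref{two} with $D=2/9$ and $p_2>p_1$. Since
$k\le0$, we have $p_1p_2\le2/9$, hence $p_2\ge2/3$ and
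$\dot r\ge(1-e^{-r})/3$ for all times. As $t\to-\infty$ we have $r\to0$,
so that $u$ approaches the translates of $\varphi$ in $L^1$ and $H^1$.
As $t\to+\infty$ we have $r\to\infty$ and $\|u\|_{L^\infty}\to2/3$.
Since $u$ is uniformly Lipschitz, it then stays away from these
translates in both norms.
\end{proof}

\subsection{An inelastic collision}

From now on $k>0$. We first record how the leading peakon escapes. Let
$g=q_n-q_{n-1}$. By \eqref{ode}, the mass $p_n$ is nondecreasing, and
\[
  \dot g\,\ge\,(1-e^{-g})\Bigl(p_n-\sum_{j<n}p_j\Bigr)\,,\qquad
  \dot p_n\,\le\,kM^2e^{-g}\,,\qquad 0\,\le\,\dot q_n-p_n\,\le\,Me^{-g}\,.
\]
Assume that $M\le2$ and that $p_n-\sum_{j<n}p_j\ge2/3$ at some time
$t_0$. Then, as $t\to+\infty$,
\begin{equation}\label{escape}
  g(t)\ge t/2-O(1)\,,\qquad (p_n,q_n)=(P,Pt+y)+O(e^{-t/2})\,,
\end{equation}
for some constants $P$ and $y$, and the last estimate can be
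differentiated once. If in addition $g(t_0)\ge1$, then
\begin{equation}\label{gain}
  0\,\le\,P-p_n(t_0)\,\le\,Ce^{-g(t_0)}\,,
\end{equation}
where $C$ depends only on $k$. Symmetric statements hold for the first
peakon as $t\to-\infty$.

\begin{lemma}\label{three}
Let $k>0$, $k\neq1,2$. There are constants $d_+>d_->0$ and, for small
$\e>0$, a three-peakon solution of mass one such that
\[
  p_1(-\infty)=1-s_-\,,\qquad p_3(+\infty)=1-s_+\,,\qquad\hbox{where}\quad
  \lim_{\e\to0}\,s_\pm/\e\,=\,d_\pm\,.
\]
\end{lemma}

\begin{proof}
Let $r_i=q_{i+1}-q_i$, $\zeta_i=1-e^{-r_i}$, and $Z=1-e^{-r_1-r_2}$, so
that $D=p_1p_2\zeta_1^k+p_2p_3\zeta_2^k+p_1p_3Z^k$. As in \eqref{two},
the interaction within a pair does not change the corresponding term of
$D$. Collecting the effect of the third peakon on each pair, we find
\[
  \dot D=kp_1p_2p_3\,\Theta\,,\qquad
  \Theta=Z^{k-1}(\zeta_1-\zeta_2)-\zeta_1^k(1-\zeta_2)+\zeta_2^k(1-\zeta_1)\,.
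\]
We have $|\Theta|\le3Z^k$. Moreover $\Theta$ vanishes for $\zeta_2=1$,
and $\partial\Theta/\partial\zeta_2$ is bounded for $\zeta_2\ge1/2$.
Hence $|\Theta|\le CZ^ke^{-r_2}$. It follows that
$|\dot D|/D\le Cp_2e^{-r_2}\le C\dot p_3/p_3$, and therefore
\begin{equation}\label{tail}
  \bigl|\ln\bigl(D(t)/D(t_0)\bigr)\bigr|\,\le\,C\,|\ln p_3(t_0)|\,,\qquad t\ge t_0\,.
\end{equation}

Let $F_1=p_2+p_3$, $F_2=p_3$, and $r_i=\e^{1/k}\rho_i$. As $\e\to0$,
system \eqref{ode} converges to
\[
  \dot F_i=kF_i(1-F_i)\,,\qquad \dot\rho_i=(2F_i-1)\rho_i\,,\qquad i=1,2\,.
\]
For any $\lambda>0$, this limiting system has the solution
\[
  F_1=\frac{e^{kt}}{1+e^{kt}}\,,\quad F_2=\frac{e^{kt}}{2+e^{kt}}\,,\quad
  \rho_1=e^{-t}(1+e^{kt})^{2/k}\,,\quad
  \rho_2=\lambda e^{-t}\bigl(1+\tfrac12e^{kt}\bigr)^{2/k}\,.
\]
We take the solution of \eqref{ode} with the same values of $F_i,\rho_i$
at $t=0$. On bounded time intervals, $D/\e$ converges to
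$p_1p_2\rho_1^k+p_2p_3\rho_2^k+p_1p_3(\rho_1+\rho_2)^k$, evaluated on
the explicit solution. The limits of this expression as $t\to\mp\infty$
are
\[
  d_-=\frac12+\frac12(1+\lambda)^k\,,\qquad
  d_+=\bigl(1+4^{-1/k}\lambda\bigr)^k+\frac14\,\lambda^k\,.
\]

If $t_0$ is large and $\e$ is small, then $p_3(t_0)$ is close to one. By
\eqref{escape} we have $r_2\to\infty$, so that
\[
  s_+(1-s_+)\,\le\,\liminf_{t\to+\infty}D(t)\,\le\,\limsup_{t\to+\infty}D(t)\,\le\,s_+\,.
\]
Using \eqref{tail}, and letting first $\e\to0$ and then $t_0\to\infty$,
we obtain $s_+/\e\to d_+$. The symmetric argument gives $s_-/\e\to d_-$.
Finally,
\[
  d_+-d_-\,=\,\frac14\,\lambda^k+k\Bigl(4^{-1/k}-\frac12\Bigr)\lambda+O(\lambda^2)\,,
  \qquad\hbox{as }\lambda\to0\,.
\]
The first term dominates if $k<1$, and the second one if $k>1$ and
$k\neq2$. Thus $d_+\neq d_-$ for small $\lambda$. The symmetry
$(x,t)\mapsto(-x,-t)$ exchanges $d_+$ and $d_-$, so we may assume
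$d_+>d_-$.
\end{proof}

\subsection{Instability in the energy space}

We now repeat this collision many times. The following lemma is proved
in Section~\ref{sec:app}.

\begin{lemma}\label{glue}
There is $\eta=\eta(k)\in(0,1/6]$ with the following property. Let $\cS$
be an $n$-peakon solution with $p_n(+\infty)=P$, and let $\cS'$ be an
$n'$-peakon solution with $p_1'(-\infty)=P$. Assume that $|P-1|<\eta$
and that their masses $M,M'$ are less than $P+\eta$. Given $t_1>0$,
there are $(n+n'-1)$-peakon solutions $\cS^T$ such that, as
$T\to\infty$:

{\rm(i)} at time $0$, the first $n$ peakons converge to $\cS(0)$, while
the others recede to $+\infty$ and their total mass tends to $M'-P$;

{\rm(ii)} at time $T+t_1$, the masses and mutual distances of the last
$n'$ peakons converge to those of $\cS'(t_1)$.
\end{lemma}

\begin{proposition}\label{prop:H1}
Let $b>1$, $b\neq2,3$. There exist $\kappa>0$ and solutions in $Y_+$,
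with $\|u_0-\varphi\|_{H^1}$ arbitrarily small, such that
$\|u(t)\|_{L^\infty}\le1-\kappa$ for all large $t$. In particular, the
peakon is unstable in $H^1$.
\end{proposition}

\begin{proof}
With the notation of Lemma~\ref{three}, let $\theta=(1-s_+)/(1-s_-)$.
Then $(1-\theta)/\e\to d_+-d_-$. Let $n_*=\lfloor\eta_1/\e\rfloor$,
where $\eta_1>0$ is fixed so that $2n_*s_-+1-\theta^{n_*}<\eta/2$ for
all small $\e$. We claim that, for $0\le n\le n_*$ and any $\delta>0$,
there is a multipeakon solution, whose last peakon has limiting mass $P$
as $t\to+\infty$, such that
\begin{equation}\label{ind}
  |P-\theta^n|\le\delta\,,\qquad M\le1+2ns_-+\delta\,,\qquad
  \|u(0)-\varphi\|_{H^1}^2\le8ns_-^2+\delta\,.
\end{equation}

For $n=0$ we take the peakon itself. Suppose the claim holds for some
$n<n_*$, and let $\cS$ satisfy \eqref{ind} with a much smaller $\delta$.
Let $\cS'$ be the solution of Lemma~\ref{three}, rescaled by the factor
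$P/(1-s_-)$. Its first peakon has mass $P$ at $-\infty$, its last one
has mass $\theta P$ at $+\infty$, and $M'-P\le2s_-$. We apply
Lemma~\ref{glue}, choosing first $t_1$ and then $T$ large. By (ii) and
\eqref{gain}, the limiting mass of the last peakon of $\cS^T$ is as
close to $\theta P$ as we wish. By (i), the two new peakons add at most
$2s_-+o(1)$ to the mass. They are asymptotically orthogonal in $H^1$ to
the previous perturbation, and $\|\varphi\|_{H^1}^2=2$, so they add at
most $8s_-^2+o(1)$ to its squared norm. This proves the claim for $n+1$.

We finally take $n=n_*$ and $\delta=\e$. As $\e\to0$, the right-hand
side of the last inequality in \eqref{ind} tends to zero, whereas $P$
tends to $e^{-(d_+-d_-)\eta_1}<1$. By \eqref{escape}, the last peakon
separates from the others, whose total mass is eventually less than
$\eta$. Hence $\|u(t)\|_{L^\infty}\to P$ as $t\to+\infty$.
\end{proof}


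\section{Appendix: Gluing two multipeakon solutions}\label{sec:app}

We prove Lemma~\ref{glue}. Here $C$ depends only on $k$, while $K$ may
depend on $\cS$, $\cS'$, $t_1$ and $\eta$, but not on $T$.

By \eqref{escape}, the last peakon of $\cS$ is asymptotic to a free
motion $z_0(t)=(P,Pt+y)$ as $t\to+\infty$. We delay $\cS'$ by the time
$T$, and we translate it so that its first peakon is asymptotic to the
same motion as $t\to-\infty$. Let $z(t)$ and $z'(t)$ denote the mass and
position of these two peakons. On $[0,T+t_1]$ we define an approximate
solution of \eqref{ode}. It consists of the first $n-1$ peakons of
$\cS$, a middle peakon $z+z'-z_0$, and the last $n'-1$ peakons of
$\cS'$. For large $T$ its masses are positive, and their sum is
$M+M'-P\le2$.

For $t\le T/2$, the middle peakon differs from $z$ by at most
$Ke^{-T/4}$, together with its time derivative. The front group is then
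at distance at least $T/4-K$ from all the other peakons, and from $z'$.
For $t\ge T/2$ the same holds with $z$ and $z'$ exchanged, and with the
rear group in place of the front one. Hence \eqref{ode} is satisfied on
$[0,T+t_1]$ up to an error of size $Ke^{-T/4}$. Moreover, by
\eqref{escape} and the assumption on the masses, the approximate
solution satisfies, for all $i$,
\begin{equation}\label{coupling}
  \sum_{j\neq i}p_j\,e^{-|q_i-q_j|}\,\le\,2\omega(t)\,,\qquad
  \omega(t)=\eta+K\bigl(e^{-t/2}+e^{-(T-t)/2}\bigr)\,.
\end{equation}

Let $\cS^T$ be the exact solution with the same data at time $0$. Then
(i) holds by construction. Let $E_p$ be the sum of the absolute errors
in the masses, and $E_q$ the largest absolute error in the positions. As
long as $E_p+E_q\le\eta$, the bound \eqref{coupling} remains valid, with
a larger numerical constant, on the segment that joins the two
solutions. The mean value theorem then gives
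\[
  \dot E_q\,\le\,E_p+C\omega E_q+Ke^{-T/4}\,,\qquad
  \dot E_p\,\le\,C\omega(E_p+E_q)+Ke^{-T/4}\,.
\]
Since $\omega\ge\eta$, the quantity $E=E_p+\sqrt\eta\,E_q$ satisfies
$\dot E\le C\eta^{-1/2}\omega E+Ke^{-T/4}$. We fix $\eta$ so that
$C\sqrt\eta\le1/8$. As $\omega-\eta$ has a bounded integral, Gronwall's
lemma yields $E\le Ke^{-T/8}$. For large $T$ the condition
$E_p+E_q\le\eta$ therefore persists on $[0,T+t_1]$, and (ii) follows.\qed

\begin{thebibliography}{CPKL}

\bibitem[Be]{Be} T.~B. Benjamin, The stability of solitary waves,
\emph{Proc. Roy. Soc. London Ser. A} 328 (1972), 153--183.

\bibitem[CPKL]{CPKL} E.~G. Charalampidis, R. Parker, P.~G. Kevrekidis
and S. Lafortune, The stability of the $b$-family of peakon equations,
\emph{Nonlinearity} 36 (2023), 1192--1217.

\bibitem[CM]{CM} A. Constantin and L. Molinet, Global weak solutions for
a shallow water equation, \emph{Comm. Math. Phys.} 211 (2000), 45--61.

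\bibitem[CS]{CS} A. Constantin and W.~A. Strauss, Stability of peakons,
\emph{Comm. Pure Appl. Math.} 53 (2000), 603--610.

\bibitem[DHH]{DHH} A. Degasperis, D.~D. Holm and A.~N.~W. Hone,
Integrable and non-integrable equations with peakons, in \emph{Nonlinear
Physics: Theory and Experiment II}, World Scientific, 2003, 37--43.

\bibitem[EM]{EM} K. El Dika and L. Molinet, Stability of multipeakons,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009),
1517--1532.

\bibitem[EY]{EY} J. Escher and Z. Yin, Well-posedness, blow-up
phenomena, and global solutions for the $b$-equation, \emph{J. Reine
Angew. Math.} 624 (2008), 51--80.

\bibitem[GTZ]{GTZ} T. Gallay, B. Texier and K. Zumbrun, On nonlinear
stabilization of linearly unstable maps, \emph{J. Nonlinear Sci.} 27
(2017), 1641--1666.

\bibitem[HS]{HS} D.~D. Holm and M.~F. Staley, Wave structure and
nonlinear balances in a family of evolutionary PDEs, \emph{SIAM J. Appl.
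Dyn. Syst.} 2 (2003), 323--380.

\bibitem[KM]{KM} B. Khorbatly and L. Molinet, On the orbital stability
of the Degasperis-Procesi antipeakon-peakon profile, \emph{J.
Differential Equations} 269 (2020), 4799--4852.

\bibitem[LP1]{LP1} S. Lafortune and D.~E. Pelinovsky, Spectral
instability of peakons in the $b$-family of the Camassa-Holm equations,
\emph{SIAM J. Math. Anal.} 54 (2022), 4572--4590.

\bibitem[LP2]{LP2} S. Lafortune and D.~E. Pelinovsky, Stability of
smooth solitary waves in the $b$-Camassa-Holm equation, \emph{Phys. D}
440 (2022), 133477.

\bibitem[LL]{LL} Z. Lin and Y. Liu, Stability of peakons for the
Degasperis-Procesi equation, \emph{Comm. Pure Appl. Math.} 62 (2009),
125--146.

\bibitem[LoL]{LoL} T. Long and C. Liu, Orbital stability of smooth
solitary waves for the $b$-family of Camassa-Holm equations, \emph{Phys.
D} 446 (2023), 133680.

\bibitem[MM]{MM} Y. Martel and F. Merle, Asymptotic stability of
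solitons for subcritical generalized KdV equations, \emph{Arch. Ration.
Mech. Anal.} 157 (2001), 219--254.

\bibitem[Mo1]{Mo1} L. Molinet, A Liouville property with application to
asymptotic stability for the Camassa-Holm equation, \emph{Arch. Ration.
Mech. Anal.} 230 (2018), 185--230.

\bibitem[Mo2]{Mo2} L. Molinet, A rigidity result for the Holm-Staley
$b$-family of equations with application to the asymptotic stability of
the Degasperis-Procesi peakon, \emph{Nonlinear Anal. Real World Appl.}
50 (2019), 675--705.

\bibitem[NP]{NP} F. Natali and D.~E. Pelinovsky, Instability of
$H^1$-stable peakons in the Camassa-Holm equation, \emph{J. Differential
Equations} 268 (2020), 7342--7363.

\end{thebibliography}

\end{document}
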